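\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\M{\mathcal M}
\def\cS{\mathcal S}

\begin{document}

\begin{center}
{\LARGE\bf A Wiener criterion for fully nonlinear parabolic equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\Omega$ be a bounded open subset of $\R^{d+1}$ with the origin on its boundary. For the heat equation, the classical theorems of Landis and of Evans and Gariepy decide by the divergence of a series whether the origin is regular for the Dirichlet problem. In this paper, we obtain such a test for all uniformly parabolic equations $u_t=F(D^2u,x,t)$ which obey the comparison principle, among them the Pucci, Bellman, Isaacs and $G$-heat equations. Neither convexity nor homogeneity of $F$ is assumed, and $\Omega$ is arbitrary. The terms of the series are the potentials of the parts of $\Omega^c$ in the slabs $-t_k\le t\le -t_{k+2}$, and the test holds once $t_k/t_{k+1}$ exceeds a fixed power of $\log k$. The main tool is a Harnack inequality without time lag between a subsolution and a supersolution. We also show that a logarithmic growth is needed: for a Bellman equation with constant coefficients, the test fails when $t_k/t_{k+2}=o(\log k)$, and in particular for every geometric sequence.
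\end{abstract}

\section{Introduction and main results}\label{sec1}

Boundary regularity is well understood for the classical linear equations. By Wiener's theorem \cite{Wiener}, a boundary point is regular for the Laplace equation exactly when a series of capacities diverges. The heat equation is more delicate. Petrovsky \cite{Petrovsky} found that a point may lose its regularity when the diffusion coefficient is multiplied by a constant, so that estimates with unspecified Gaussian constants cannot decide the question. Landis \cite{Landis} characterized the regular points by a series of potentials of rapidly shrinking shells. The criterion with geometric shells and thermal capacities is due to Lanconelli \cite{Lanconelli} (necessity) and Evans and Gariepy \cite{EG} (sufficiency). In this paper, we look for a series test for the fully nonlinear equation
\begin{equation}\label{eq}
u_t=F(D^2u,x,t).
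\end{equation}
Equations of this form govern controlled diffusions, stochastic differential games and Peng's $G$-Brownian motion \cite{Peng}.

The tests for the heat equation have been extended to several linear classes, including divergence form operators with smooth or $C^1$-Dini coefficients (cf. Garofalo and Lanconelli \cite{GL}, Fabes, Garofalo and Lanconelli \cite{FGL}) and, in the form of Landis, Kolmogorov and H\"ormander operators (cf. Kogoj, Lanconelli and Tralli \cite{KLT}, Tralli and Uguzzoni \cite{TU}). The last two papers are the closest to ours. They use potentials of shells at scales $q^{k\log k}$, $0<q<1$, and we follow them and \cite{Landis} in working with potentials and with shells which shrink faster than geometrically. In the elliptic case there are also tests for linear non-divergence equations (cf. Bauman \cite{Bauman}), for equations of $p$-Laplace type (cf. Kilpel\"ainen and Mal\'y \cite{KM}) and for Hessian equations (cf. Labutin \cite{Labutin}). For (\ref{eq}), sufficient conditions such as the exterior cone condition are available (cf. Wang \cite{Wang}, Crandall et al.\ \cite{CKLS}). As far as we know, no necessary and sufficient series test has been given for general open sets, even for the parabolic Pucci equations.

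We will prove such a test. With $t_k=1/k!$, for example, it says that the origin is regular if and only if
$$\sum_k\big|h^a_{E_k}(0)\big|=\infty\ \text{ for every } a\ne0,\qquad E_k=\Omega^c\cap\{-t_k\le t\le -t_{k+2}\},$$
where $h_E^a$ is the potential which takes the value $a$ on $E$. The much thinner slabs given by $t_k=q^{k\log\log k}$ are also allowed, with a small $q$ depending on the dimension and the ellipticity constants. We will further show that geometric slabs, which suffice for the heat equation, do not suffice for (\ref{eq}).

The linear proofs rest on the fundamental solution and on the sub-additivity of $h_E^a$ in $E$. For (\ref{eq}) there is no representation by a fundamental solution, and sub-additivity fails, even up to a constant factor (cf. Lemma \ref{lempair}). Our substitute has two parts. First, the difference of two potentials is a subsolution of Pucci's equation wherever the two sets agree, including on the sets themselves. Second, a subsolution which stays below a supersolution over a long range of scales is controlled by the value of that supersolution at one point.

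The rest of this section contains the definitions. The Harnack inequalities are proved in Section \ref{sec2}, and the criterion is stated and proved in Section \ref{sec3}. Section \ref{sec4} deals with the thickness of the slabs.

Points of $\R^{d+1}$ are written $z=(x,t)$. We put $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r=Q_r(0)$. The upper and lower semicontinuous envelopes of $w$ are $w^*$ and $w_*$. For fixed $0<\lambda\le\Lambda$ and a symmetric matrix $A$, the Pucci operators are
$$\M^+(A)=\Lambda\,{\rm tr}A^+-\lambda\,{\rm tr}A^-,\qquad \M^-(A)=-\M^+(-A).$$
Unless stated otherwise, $c,C,C_0,\ldots$ are positive constants depending only on $d,\lambda,\Lambda$. Subsolutions and supersolutions are understood in the viscosity sense \cite{CIL}. They are locally bounded, and upper and lower semicontinuous respectively. Throughout the paper, $F$ is continuous and satisfies the following conditions.
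\begin{description}
\item[\rm (a)] Ellipticity: $F(0,z)=0$ and $\M^-(A-B)\le F(A,z)-F(B,z)\le\M^+(A-B)$.
\item[\rm (b)] Comparison: if $w$ is a bounded subsolution and $v$ a bounded supersolution of (\ref{eq}) in a bounded open set $U$, and $\limsup w\le\liminf v$ at every point of $\partial U$, then $w\le v$ in $U$.
\end{description}
Condition (b) follows from (a) when $F$ does not depend on $z$. It also holds for Bellman and Isaacs operators with uniformly Lipschitz coefficients (cf. Sections 3 and 8 of \cite{CIL}). The dual operator $\widetilde F(A,z)=-F(-A,z)$ again satisfies (a) and (b).

A {\em Pucci subsolution} is a subsolution of $w_t=\M^+(D^2w)$, and a {\em Pucci supersolution} is a supersolution of $u_t=\M^-(D^2u)$. By (a), these classes contain the subsolutions and the supersolutions of (\ref{eq}) respectively. We call a smooth function $\psi$ a {\em barrier} if $\psi_t\ge\M^+(D^2\psi)$. Examples are $|x|^2+2d\Lambda t$, and $1/(T-t)$ for $t<T$. Subtracting a barrier preserves both the subsolutions of (\ref{eq}) and the Pucci subsolutions.

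\begin{definition}\label{defreg}
Let $\Omega\subset\R^{d+1}$ be bounded and open, and $f\in C(\partial\Omega)$. The lower Perron solution $\underline Hf$ is the supremum of the bounded subsolutions $v$ in $\Omega$ with $\limsup v\le f$ on $\partial\Omega$. The upper Perron solution $\overline Hf$ is defined symmetrically. A point $z_0\in\partial\Omega$ is regular if, for every $f$, both $\underline Hf(z)$ and $\overline Hf(z)$ tend to $f(z_0)$ as $z\to z_0$. It is lower regular if $\liminf_{z\to z_0}\underline Hf(z)\ge f(z_0)$ for every $f$.
\end{definition}
By (b), $\underline Hf\le\overline Hf$. So a point is regular if and only if it is lower regular for both $F$ and $\widetilde F$.

\begin{definition}\label{defpot}
Let $E\subset\R^{d+1}$ be a closed set on which $t$ is bounded below, and $a>0$. Denote by $\cS_E^a$ the class of upper semicontinuous functions $w:\R^{d+1}\to[0,a]$ which are subsolutions of (\ref{eq}) in $E^c$ and vanish for all sufficiently negative $t$. The potential of $E$ at level $a$ is
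$$h_E^a=\sup\{w:\ w\in\cS_E^a\}.$$
The potential at level $-a$ is $h_E^{-a}=-\widetilde h_E^a$, where $\widetilde h$ is formed with $\widetilde F$ in place of $F$.
\end{definition}
For $a>0$, $h_E^a$ is non-decreasing in $E$. For the heat equation, $h_E^1$ coincides outside $E$ with the usual equilibrium potential.

\section{Harnack inequalities}\label{sec2}

We begin with the known estimates which will be needed. The first is the maximum principle. The other two are the local maximum principle and the weak Harnack inequality of Krylov and Safonov \cite{KS}, in the viscosity form of Wang \cite{Wang} (see also \cite{IS}).

\begin{lemma}\label{lemknown}
There is $\epsilon_0=\epsilon_0(d,\lambda,\Lambda)>0$ such that the following hold, where $\|w\|_Q=\big(|Q|^{-1}\int_Q|w|^{\epsilon_0}\big)^{1/\epsilon_0}$.
\begin{description}
\item[\rm (i)] Let $w$ be a Pucci subsolution, bounded above, in an open set $U$ on which $t$ is bounded below, and let $T\le\infty$. If $\limsup w\le0$ on $\partial U\cap\{t<T\}$, then $w\le0$ in $U\cap\{t<T\}$.
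\item[\rm (ii)] If $w\ge0$ is a Pucci subsolution in $Q_r(z)$, then $w(z)\le C\|w\|_{Q_r(z)}$.
\item[\rm (iii)] If $u\ge0$ is a Pucci supersolution in $\R^{d+1}$, then
\begin{equation}\label{eqWH}
\|u\|_{Q_r(x,t)}\le Cu(x',t')\quad\text{whenever } |x'-x|\le3r,\ \ 2r^2\le t'-t\le5r^2.
\end{equation}
\end{description}
\end{lemma}
Parts (ii) and (iii) are often stated for continuous functions and for cylinders of other proportions. The above form follows by sup- and inf-convolution and a finite covering.

The next lemma is the usual chain argument, written for a pair of functions.

\begin{lemma}\label{lemchain}
Let $u\ge0$ be a Pucci supersolution in $\R^{d+1}$, and let $w$ be a Pucci subsolution in $Q_r(x,t)$ with $0\le w\le u$ there. If $4r^2\le t'-t\le100r^2$, then
\begin{equation}\label{eqchain}
w(x,t)\le\exp\Big\{C_0\Big(1+\frac{|x'-x|^2}{r^2}\Big)\Big\}\,u(x',t')\quad\text{for all } x'\in\R^d.
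\end{equation}
\end{lemma}
{\bf Proof.} Put $z_0=(x,t+3r^2)$. By Lemma \ref{lemknown} (ii) and (iii), $w(x,t)\le C\inf_{Q_r(z_0)}u$. Let
$$T=t'-t-3r^2\in[r^2,97r^2],\qquad n=\lceil33+|x'-x|^2/r^2\rceil,\qquad \rho^2=T/(3n).$$
Then $\rho\le r$ and $|x'-x|/n\le2\rho$. Divide the segment from $z_0$ to $z_n=(x',t')$ into $n$ equal parts by points $z_i$. Consecutive points differ by $3\rho^2$ in time and by at most $2\rho$ in space. So (\ref{eqWH}) gives $\inf_{Q_\rho(z_i)}u\le C\inf_{Q_\rho(z_{i+1})}u$. Hence $w(x,t)\le C^{n+1}u(x',t')$. $\Box$

\bigskip
The third lemma is our main inequality. The two functions are now compared on the same cylinder, where they are not assumed to be ordered. For a single solution, Harnack inequalities without time lag are known under zero lateral data (cf. Fabes, Safonov and Yuan \cite{FSY}) and, for bounded solutions of the heat equation, from Hamilton's gradient estimate \cite{Hamilton}.

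\begin{lemma}\label{lemkey}
There is $\gamma=\gamma(d,\lambda,\Lambda)\in(0,1]$ with the following property. Let $0<\sigma<\tau$ and $a>0$. Suppose that $u\ge0$ is a Pucci supersolution in $\R^{d+1}$, that $w$ is a Pucci subsolution in $\{t>-\tau\}$ with $0\le w\le a$, and that $w\le u$ in $\{-\tau<t<-\sigma\}$. Then
\begin{equation}\label{eqkey}
\sup_{Q_{\sqrt\sigma}}w\le C\Big(\inf_{Q_{\sqrt\sigma}}u+a\exp\big\{-(\tau/2\sigma)^\gamma\big\}\Big).
\end{equation}
\end{lemma}
{\bf Proof.} By scaling, we may assume $a=\sigma=1$. Write $\tau=2L$. We may also assume $L>5$, since otherwise (\ref{eqkey}) holds with $C=e^5$.

For $4\le s\le L$, apply Lemma \ref{lemchain} at the point $(x,-s)$ with $r=\sqrt s/4$ and $(x',t')\in Q_1$. This is allowed, because $Q_r(x,-s)\subset\{-2L<t<-1\}$ and $12r^2\le t'+s\le20r^2$. We obtain
\begin{equation}\label{eqgauss}
w(x,-s)\le\exp\big\{C_1(1+|x|^2/s)\big\}\inf_{Q_1}u,\qquad x\in\R^d,\ \ 4\le s\le L.
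\end{equation}
The constant $C_1$ is too large for this bound to be propagated up to $t=0$. We use the long time interval to replace it by a small one. Put
$$\kappa=\frac1{8\Lambda},\qquad\gamma=\min\Big\{1,\frac\kappa{4C_1}\Big\},\qquad\mu=\inf_{Q_1}u+e^{-L^\gamma},$$
and fix $N\ge1$ such that $\kappa N/(4C_1)\ge\kappa/2+d/4$. Define
$$\psi(x,t)=\mu\exp\big\{Ns^\gamma+\kappa|x|^2/s\big\},\qquad s=-t.$$
Since $\psi$ is convex in $x$, we have $\M^+(D^2\psi)=\Lambda\Delta\psi$, and so
\begin{equation}\label{eqpsi}
\frac s\psi\big(\psi_t-\M^+(D^2\psi)\big)=\frac{\kappa|x|^2}{2s}-\gamma Ns^\gamma-\frac d4.
\end{equation}
Consider a point with $4\le s\le L$ at which $w>\psi$. By (\ref{eqgauss}), $|x|^2/s>Ns^\gamma/C_1-1$ there. So the right side of (\ref{eqpsi}) is greater than
$$\frac\kappa{4C_1}Ns^\gamma-\frac\kappa2-\frac d4\ge0.$$
Thus $\psi_t>\M^+(D^2\psi)$ at every such point.

Let $\delta>0$. On $\R^d\times[-L,-4)$, the function $w-\psi-\delta/(-4-t)$ is upper semicontinuous, and it tends to $-\infty$ as $|x|\to\infty$ or $t\to-4$. It is negative at $t=-L$, because $\psi\ge\mu e^{L^\gamma}\ge1$ there. If it were positive somewhere, it would have an interior maximum with $w>\psi$. The subsolution inequality would then give $\psi_t\le\M^+(D^2\psi)$ at that point, a contradiction. Letting $\delta\to0$ and taking $t=-5$, we get
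$$w(x,-5)\le\mu e^{5N}\exp\{|x|^2/(40\Lambda)\}.$$

Finally, the function $\chi=(5-t)^{-d/2}\exp\{|x|^2/(4\Lambda(5-t))\}$ satisfies $\chi_t=\Lambda\Delta\chi=\M^+(D^2\chi)$ for $t<5$, and $w\le C\mu\chi$ at $t=-5$. By Lemma \ref{lemknown} (i), $w\le C\mu\chi$ for $-5<t<1$. Since $\chi\le C$ on $Q_1$, (\ref{eqkey}) follows. $\Box$

\section{The regularity of boundary points}\label{sec3}

Let $\Omega\subset\R^{d+1}$ be a bounded open set. After a translation, the boundary point under study is the origin. For a strictly decreasing sequence $t_k\to0$, we write
\begin{equation}\label{eqEk}
E_k=\Omega^c\cap\{-t_k\le t\le-t_{k+2}\}.
\end{equation}
The criterion reads as follows.

\begin{theorem}\label{thmain}
There is $m=m(d,\lambda,\Lambda)$ such that the following holds for every $F$ satisfying (a) and (b), and every bounded open set $\Omega$ with $0\in\partial\Omega$. Suppose that
\begin{equation}\label{eqratio}
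t_k/t_{k+1}\ge(\log k)^m\quad\text{for all large } k.
\end{equation}
\begin{description}
\item[\rm (i)] The origin is lower regular if and only if $\sum_{k=1}^\infty h_{E_k}^a(0)=\infty$ for every $a>0$.
\item[\rm (ii)] The origin is regular if and only if
\begin{equation}\label{eqseries}
\sum_{k=1}^\infty\big|h_{E_k}^a(0)\big|=\infty
\end{equation}
for every $a\ne0$.
\end{description}
\end{theorem}

The sequence $t_k=(\log k)^{-mk}$, $k\ge3$, satisfies (\ref{eqratio}), and $t_k=1/k!$ satisfies it for all operators at once. For the equations of control theory and of games, the number of series can be reduced.

\begin{corollary}\label{cor}
Assume (\ref{eqratio}), and let $F$ be positively homogeneous of degree one in $A$. Then the origin is regular if and only if (\ref{eqseries}) holds for $a=1$ and $a=-1$. If $F$ is also convex in $A$, as for $\M^+$ and the $G$-heat equation, it is enough to test $a=-1$. If $F$ is concave in $A$, it is enough to test $a=1$.
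\end{corollary}
Indeed, homogeneity gives $h_E^{\pm a}=ah_E^{\pm1}$ for $a>0$. If $F$ is also convex, then $\widetilde F\le F$. So every subsolution for $\widetilde F$ is one for $F$, and $|h_E^{-1}|\le h_E^1$. The concave case is symmetric.

\bigskip
Three lemmas are needed for Theorem \ref{thmain}. The first collects the basic properties of potentials. Its proof follows Ishii's version of Perron's method \cite{Ishii,CIL}.

\begin{lemma}\label{lempot}
Let $a>0$ and let $E,E'\subset\{t\ge T_0\}$ be closed.
\begin{description}
\item[\rm (i)] $h_E^a\in\cS_E^a$. Moreover, $h_E^a=a$ on $E$ and $h_E^a=0$ in $\{t<T_0\}$.
\item[\rm (ii)] If $E$ and $E'$ agree in $\{t<T\}$, then $h_E^a=h_{E'}^a$ in $\{t<T\}$.
\item[\rm (iii)] $h_E^a$ is the pointwise decreasing limit of supersolutions of (\ref{eq}) in $\R^{d+1}$. Consequently, (\ref{eqWH}) and Lemmas \ref{lemchain} and \ref{lemkey} remain true with $u=h_E^a$.
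\end{description}
\end{lemma}
{\bf Proof.} Write $h=h_E^a$.

(i) By Lemma \ref{lemknown} (i), all members of $\cS_E^a$ vanish in $\{t<T_0\}$. The envelope $h^*$ is a subsolution in $E^c$ (cf. Lemma 4.2 of \cite{CIL}). So $h^*\in\cS_E^a$ and $h=h^*$. A member of $\cS_E^a$ stays in the class when it is redefined as $a$ on $E$. Hence $h=a$ on $E$.

(ii) For $\delta>0$, consider the function equal to $(h-\delta/(T-t))^+$ for $t<T$ and to $0$ for $t\ge T$. It vanishes near $t=T$ and belongs to $\cS_{E'}^a$. Letting $\delta\to0$ gives $h\le h_{E'}^a$ in $\{t<T\}$. The reverse inequality is symmetric.

(iii) We first show that $h_*$ is a supersolution in all of $\R^{d+1}$. Suppose that $\varphi$ is smooth, that $h_*-\varphi$ has a strict local minimum $0$ at $z$, and that $\varphi_t<F(D^2\varphi,z)$ at $z$. If $h_*(z)=a$, then $\varphi$ has a local maximum at $z$. This gives $\varphi_t=0\ge F(D^2\varphi,z)$, which is impossible. So $\varphi(z)<a$.

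Choose a small closed ball $B$ centered at $z$, and then $\delta>0$, such that $\varphi+\delta$ is a subsolution less than $a$ in $B$ and $\varphi+\delta<h_*$ on $\partial B$. The function equal to $\max\{h,\varphi+\delta\}$ in $B$ and to $h$ elsewhere belongs to $\cS_E^a$. Hence $h\ge\varphi+\delta$ in $B$, which contradicts $h_*(z)=\varphi(z)$.

Now let $E^\delta$ be the closed $\delta$-neighborhood of $E$ and $u_\delta=(h_{E^\delta}^a)_*$. By what was just shown, $u_\delta$ is a non-negative supersolution, and it equals $a$ near $E$. For $\epsilon>0$, apply (b) to $u_\delta$ and the subsolution
$$h-\epsilon\big(|x|^2+2d\Lambda(t-T_0+1)\big)$$
in the intersection of $E^c\cap\{t>T_0-1\}$ with a large ball. Letting the radius tend to infinity and then $\epsilon\to0$, we get $h\le u_\delta\le h_{E^\delta}^a$. As $\delta\downarrow0$, the functions $h_{E^\delta}^a$ decrease to a member of $\cS_E^a$, since a decreasing limit of non-negative subsolutions is a subsolution. So $u_\delta\downarrow h$. The last assertion follows by applying each inequality to $u_\delta$ at a fixed point and letting $\delta\to0$. $\Box$

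\bigskip
The second lemma takes the place of sub-additivity. It requires no regularity of the sets.

\begin{lemma}\label{lemdiff}
Let $E\subset E'$ be as in Definition \ref{defpot}, $a>0$, and let $U$ be an open set with $E\cap U=E'\cap U$. Then $w=(h_{E'}^a-h_E^a)^*$ is a Pucci subsolution in $U$, and $0\le w\le h_{E'}^a$.
\end{lemma}
{\bf Proof.} Write $h=h_E^a$ and $h'=h_{E'}^a$. The bounds hold because $0\le h\le h'$ and $h'$ is upper semicontinuous.

Suppose that $\varphi$ is smooth, that $w-\varphi$ has a strict local maximum $0$ at $z\in U$, and that $\varphi_t>\M^+(D^2\varphi)$ at $z$. If $w(z)=0$, then $\varphi$ has a local minimum at $z$. This gives $\varphi_t=0\le\M^+(D^2\varphi)$, which is impossible. So $\varphi(z)>0$.

Choose a closed ball $B\subset U$ centered at $z$, and then $\delta>0$, such that $\psi=\varphi-\delta$ is a positive barrier in $B$ and $\psi>w$ on $\partial B$. Then $h'-\psi$ is at most $a$ in $B$, is less than $h$ near $\partial B$, and is a subsolution in the interior of $B$ outside $E$. So the function equal to $\max\{h,h'-\psi\}$ in $B$ and to $h$ elsewhere belongs to $\cS_E^a$. It follows that $h'-h\le\psi$ in $B$. Hence $w(z)\le\varphi(z)-\delta$, a contradiction. $\Box$

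\bigskip
The last lemma expresses lower regularity through potentials. Write $K_\tau=\Omega^c\cap\{t\ge-\tau\}$.

\begin{lemma}\label{lemreg}
The origin is lower regular if and only if
\begin{equation}\label{eqlim}
\lim_{z\to0}h_{K_\tau}^b(z)=b\quad\text{for all } b>0,\ \tau>0.
\end{equation}
\end{lemma}
{\bf Proof.} Suppose that the origin is lower regular. Let $f=b\min\{1,(1+t/\tau)^+\}$, and let $v$ be a subsolution occurring in the definition of $\underline Hf$. By Lemma \ref{lemknown} (i), $v\le b$ in $\Omega$ and $v\le0$ in $\Omega\cap\{t<-\tau\}$. Extend $v^+$ by $b$ on $K_\tau$ and by $0$ on the rest of $\Omega^c$. Since $K_\tau^c=\Omega\cup\{t<-\tau\}$, the extension belongs to $\cS_{K_\tau}^b$. So $\underline Hf\le h_{K_\tau}^b$ in $\Omega$. As $f(0)=b$ and $h_{K_\tau}^b=b$ on $K_\tau$, (\ref{eqlim}) follows.

Conversely, assume (\ref{eqlim}). Let $f\in C(\partial\Omega)$, $\epsilon>0$ and $b=1+f(0)-\min f$. Choose $\delta>0$ with $f\ge f(0)-\epsilon$ on $\partial\Omega\cap Q_\delta$, and $R$ with $R\delta^2\min\{1,2d\Lambda\}\ge b$. For $0<\tau<\delta^2$, put
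$$g=\Big(h_{K_\tau}^b-R\big(|x|^2+2d\Lambda(t+2\tau)\big)\Big)^+\ \text{ for } t>-2\tau,\qquad g=0\ \text{ for } t\le-2\tau.$$
Then $g$ vanishes for $t<-\tau$ and outside $Q_\delta$. It is upper semicontinuous, at most $b$, and a subsolution in $\Omega$. So $f(0)-\epsilon-b+g\le\underline Hf$ in $\Omega$. By (\ref{eqlim}),
$$\liminf_{z\to0}\underline Hf(z)\ge f(0)-\epsilon-4d\Lambda R\tau.$$
Let $\tau\to0$ and then $\epsilon\to0$. $\Box$

\bigskip
{\bf Proof of Theorem \ref{thmain}.} Part (ii) follows by applying (i) to $F$ and $\widetilde F$. To prove (i), take $m=3/\gamma$, where $\gamma$ is given by Lemma \ref{lemkey}. By (\ref{eqratio}), both of the sequences
$$e_k=\exp\big\{-(t_k/2t_{k+1})^\gamma\big\},\qquad e_k'=\exp\big\{-\sqrt{t_{k-1}/(d\,t_k)}\big\}$$
are summable.

We first prove the necessity. Suppose that $\sum_kc_k<\infty$, where $c_k=h_{E_k}^a(0)$ for some $a>0$. For $k<n$, let $h_{k,n}$ be the potential at level $a$ of $\Omega^c\cap\{-t_k\le t\le-t_n\}$. Let $k\le n-3$ and
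$$w=(h_{k,n}-h_{k+1,n})^*.$$
By Lemma \ref{lemdiff}, $w$ is a Pucci subsolution in $\{t>-t_{k+1}\}$, and $0\le w\le h_{k,n}\le a$. By Lemma \ref{lempot} (ii), $h_{k,n}=h_{E_k}^a$ in $\{t<-t_{k+2}\}$. So Lemma \ref{lemkey} applies with $u=h_{E_k}^a$, $\tau=t_{k+1}$ and $\sigma=t_{k+2}$. It yields
$$h_{k,n}(0)-h_{k+1,n}(0)\le C(c_k+ae_{k+1}).$$
Note that $h_{n-2,n}(0)=c_{n-2}$. Summing over $k$, we obtain
\begin{equation}\label{eqsum}
h_{j,n}(0)\le\delta_j:=C\sum_{k\ge j}(c_k+ae_{k+1})\quad\text{for all } n\ge j+2.
\end{equation}

By (\ref{eqWH}) with $u=h_{j,n}$ and $r=\sqrt{t_n}$, there is a point $z_n\in Q_r(0,-3t_n)$ with $h_{j,n}(z_n)\le C\delta_j$. Fix $j$ so large that $C\delta_j\le a/2$. The time coordinate of $z_n$ is less than $-t_n$. So Lemma \ref{lempot} (ii) gives
$$h_{K_{t_j}}^a(z_n)=h_{j,n}(z_n)\le a/2.$$
Since $z_n\to0$, (\ref{eqlim}) fails, and the origin is not lower regular.

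Next, we prove the sufficiency. Suppose that the origin is not lower regular. By Lemma \ref{lemreg}, there are $b,\tau>0$ such that $h=h_{K_\tau}^b$ satisfies
$$\beta_k:=\inf_{Q_{\sqrt{t_k}}}h\ \uparrow\ \beta<b.$$
Put $a=b-\beta$ and $c_k=h_{E_k}^a(0)$. We show that $\sum_kc_k<\infty$.

Let $k$ be so large that $t_k\le\tau$ and $2t_k\le t_{k-1}$. Define
$$\chi_k(x,t)=2e_k'\exp\Big\{\frac{\Lambda(t+2t_k)}{t_k}\Big\}\sum_{i=1}^d\cosh\frac{x_i}{\sqrt{t_k}}.$$
This is a barrier, because it is convex in $x$ and $\partial_t\chi_k=\Lambda\Delta\chi_k$. Also, $\chi_k\le Ce_k'$ in $Q_{\sqrt{t_k}}$, and $\chi_k\ge1$ when $|x|\ge\sqrt{t_{k-1}}$ and $t\ge-2t_k$. In $\{t>-2t_k\}$, consider
$$v=\beta_{k-1}+h_{E_k}^a-b\chi_k.$$
It is upper semicontinuous, at most $b$, and a subsolution outside $E_k\subset K_\tau$.

For $-2t_k<t<-t_k$ we have $h_{E_k}^a=0$. At these times, $v\le\beta_{k-1}\le h$ if $|x|<\sqrt{t_{k-1}}$, and $v\le0\le h$ otherwise. Hence the function equal to $\max\{h,v\}$ for $t>-2t_k$ and to $h$ for $t\le-2t_k$ belongs to $\cS_{K_\tau}^b$. We conclude that $h\ge v$ in $\{t>-2t_k\}$.

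On the other hand, $h_{E_k}^a$ is a Pucci subsolution in $\{t>-t_{k+2}\}$. Apply Lemma \ref{lemkey} with $w=u=h_{E_k}^a$, and with $t_{k+2}$ and $t_{k+3}$ in the roles of $\tau$ and $\sigma$. It shows that $h_{E_k}^a\ge c_k/C-ae_{k+2}$ in $Q_{\sqrt{t_{k+3}}}$. Combining this with $h\ge v$, we get
$$\beta_{k+3}-\beta_{k-1}\ge c_k/C-ae_{k+2}-Cbe_k'.$$
The left sides have sum at most $4b$. So $\sum_kc_k<\infty$, as required. $\Box$

\section{The thickness of the slabs}\label{sec4}

We now ask whether the growth condition (\ref{eqratio}) can be dropped. For the heat equation it can. There $h_{E_k}^1(0)$ is the probability that the backward space-time Brownian motion hits $E_k$. When $t_k$ is geometric, the correlations of these events decay geometrically, and the second moment form of the Borel--Cantelli lemma applies (for the probabilistic approach, cf. Uchiyama \cite{Uchiyama}).

The situation is different for a Bellman equation with only two controls. In this section, $d=2$, $\theta=1/10$ and
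\begin{equation}\label{eqF}
F(A)=\min\{A_{11}+\theta A_{22},\ \theta A_{11}+A_{22}\}.
\end{equation}
This operator is concave and positively homogeneous, with $\lambda=\theta$ and $\Lambda=1$. Its dual defines a $G$-heat equation with the same regular points. We write $h_E=h_E^1$.

\begin{theorem}\label{thsharp}
Let $F$ be given by (\ref{eqF}). Suppose that the positive sequence $t_k$ satisfies
$$\sup_kt_{k+1}/t_k<1\qquad\text{and}\qquad t_k/t_{k+2}=o(\log k).$$
Then there is a bounded open set $\Omega\subset\R^3$ for which the origin is a regular boundary point, while the sets (\ref{eqEk}) satisfy $\sum_kh_{E_k}(0)<\infty$.
\end{theorem}

The theorem covers $t_k=q^k$ for every $0<q<1$. Together, Theorems \ref{thmain} and \ref{thsharp} show that $\log\log k$ is the right order of $\log(t_k/t_{k+2})$ for a test valid for all operators. The reason is that two obstacles at very different scales may each be easy to avoid, but only by using opposite controls. The following lemma makes this precise. Denote by $\Phi$ the standard normal distribution function.

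\begin{lemma}\label{lempair}
There is an absolute constant $C$ with the following property. For every $N$ there is $b\ge1$ such that, for all sufficiently large $L$, one can find closed sets $E'\subset\{t=-L\}$ and $E''\subset\{t=-1\}$ with
$$h_{E'}(0)+h_{E''}(0)\le Cp,\qquad h_{E'\cup E''}(0)\ge Np,\qquad\text{where } p=\Phi\big(-b\sqrt{20L}\big).$$
\end{lemma}
{\bf Proof.} The constants $c,C$ below do not depend on $b$ or $L$. A subsolution for $F$ is a subsolution of each of the linear equations
\begin{equation}\label{eqlin}
v_t=v_{11}+\theta v_{22},\qquad v_t=\theta v_{11}+v_{22}.
\end{equation}
Hence, for a closed set $\Gamma\subset\R^2$ and $t>-T$, the potential of $\Gamma\times\{-T\}$ is at most the solution of either equation with the data $I_\Gamma$ at time $-T$. To see this, take bounded, uniformly continuous data $\phi\ge0$ with $\inf_\Gamma\phi>1$, and start the linear solution slightly before $-T$. Apply Lemma \ref{lemknown} (i) outside $\Gamma\times\{-T\}$, then let the starting time tend to $-T$ and $\phi\downarrow I_\Gamma$.

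We first define $E'=\{t=-L,\ x_1\ge2bL\}$. The second equation in (\ref{eqlin}) gives $h_{E'}(0)\le p$. For a lower bound, let $\alpha=2\sqrt\theta/(1+\sqrt\theta)$. For $t>-L$, put $y=(x_1-2bL)/\sqrt{2(t+L)}$ and
$$\varphi=\alpha\Phi(y/\sqrt\theta)\ \text{ if } y\le0,\qquad\varphi=1-(2-\alpha)\Phi(-y)\ \text{ if } y\ge0.$$
This is a $C^2$ function of $y$, convex for $y\le0$ and concave for $y\ge0$, and it solves $\varphi_t=F(D^2\varphi)$. When extended by $1$ on $E'$ and by $0$ on the rest of $\{t\le-L\}$, it belongs to $\cS_{E'}^1$. Since $\Phi(-r)\sim e^{-r^2/2}/(r\sqrt{2\pi})$ as $r\to\infty$, on the plane $x_1=b$ we have
$$\varphi/p\to\alpha e^{10b^2(1+t)}\quad\text{as } L\to\infty,$$
uniformly for $|t|\le1/2$. Put $\nu=pe^{5b^2/2}$. Then, for all large $L$,
\begin{equation}\label{eqline1}
h_{E'}\ge\alpha\nu\quad\text{on }\{x_1=b,\ |t|\le1/2\}.
\end{equation}

Next, for $0<\eta\le1/2$, let $g_\eta$ be the potential of the strip
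$$S_\eta=\{t=-1,\ |x_2-b-1|\le\eta\}.$$
By translation invariance, $g_\eta$ is a function $g_\eta(x_2,t)$, and $\omega(\eta):=g_\eta(b,0)$ does not depend on $b$. By parabolic scaling, $\omega(\eta/2)=g_\eta(b-1,3)$. The linear bound gives $\omega(\eta)\le\eta$. The function equal to $\big(\eta^2-(x_2-b-1)^2-2(t+1)\big)^+$ for $t\ge-1$ and to $0$ for $t<-1$ belongs to $\cS_{S_\eta}^1$. So (\ref{eqWH}) with $r=1/2$ shows that $\omega(\eta)>0$.

Let $D=\{|x_2-b-1|<1,\ t<-3/4\}$ and $M=\sup_{\partial D}g_\eta$. By Lemma \ref{lemknown} (i), $g_\eta\le M$ outside $D$. At the points of $\partial D$ with $t<-1$ we have $g_\eta=0$. At any other point $z\in\partial D$, the cylinder $Q_{1/4}(z)$ misses $S_\eta$. Applying Lemma \ref{lemchain} there with $w=u=g_\eta$ and $r=1/4$, we get
$$M\le Cg_\eta(x_2,t)\quad\text{for } b-1\le x_2\le b,\ \ -1/2\le t\le3.$$
It follows that $\omega(\eta)\le C\omega(\eta/2)$, and that
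$$g_\eta(b,t)\le C\omega(\eta)\ \text{ for all } t,\qquad g_\eta(b,t)\ge c\,\omega(\eta)\ \text{ for } |t|\le1/2.$$

For large $L$ we have $\nu\le\omega(1/2)$. Take the largest $i$ with $\omega(2^{-i})\ge\nu$, and define $E''=S_\eta$ with $\eta=2^{-i}$. Then $\nu\le\omega(\eta)\le C\nu$, and so
\begin{equation}\label{eqline2}
h_{E''}\le C\nu\ \text{ on }\{x_2=b\},\qquad h_{E''}\ge c\nu\ \text{ on }\{x_2=b,\ |t|\le1/2\}.
\end{equation}
The function $C\nu\exp\{5b(x_2-b)+\frac52b^2(t+1)\}$ solves the first equation in (\ref{eqlin}). By (\ref{eqline2}), and since $h_{E''}=0$ for $t<-1$, it dominates $h_{E''}$ on the boundary of $\{x_2<b,\ t>-2\}$. Lemma \ref{lemknown} (i) gives
$$h_{E''}(0)\le C\nu e^{-5b^2/2}=Cp.$$

Finally, we consider the union. Let $u\ge h_{E'\cup E''}$ be one of the supersolutions of Lemma \ref{lempot} (iii). By (\ref{eqline1}) and (\ref{eqline2}), $u\ge c\nu$ on the closed lateral boundary of
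$$U=\{x_1<b,\ x_2<b,\ |t|<1/2\}.$$
The two equations in (\ref{eqlin}) agree on functions of $x_1+x_2$ and $t$. So
$$v=c\nu\,\Phi\Big(\frac{x_1+x_2-2b}{\sqrt{(1+\theta)(2t+1)}}\Big)$$
solves $v_t=F(D^2v)$ in $U$, and $v-u$ is a Pucci subsolution there. We have $v\le c\nu$, and $v\to0$ at the points with $t=-1/2$, $x_1<b$, $x_2<b$. By Lemma \ref{lemknown} (i), $v\le u$ in $U$. Letting $u$ decrease to $h_{E'\cup E''}$, we obtain
$$h_{E'\cup E''}(0)\ge c\,e^{5b^2/2}\,\Phi(-2b)\,p.$$
The coefficient of $p$ tends to infinity with $b$. It remains to choose $b$ so that it exceeds $N$. $\Box$

\bigskip
{\bf Proof of Theorem \ref{thsharp}.} Put $\tau_n=1/n!$ and $p_n=\Phi(-\sqrt{\log n})$. Then $p_n\to0$ and $\sum_np_n=\infty$. Since $t_k$ decreases at least geometrically, $t_k\ge\tau_n$ implies $k=O(n\log n)$. Therefore
$$R_n:=\max\{t_k/t_{k+2}:\ t_k\ge\tau_n\}=o(\log n).$$

Let $b_j$ be given by Lemma \ref{lempair} for $N=2^j$. We choose finite blocks $I_1<I_2<\cdots$ of integers with
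\begin{equation}\label{eqblocks}
2^{-j}\le\sum_{n\in I_j}p_n\le2^{1-j},
\end{equation}
and put $L_n=(\log n)/(20b_j^2)$ for $n\in I_j$. Each block is placed so far out that, for every $n\in I_j$, Lemma \ref{lempair} applies with $b=b_j$ and $L=L_n$, and $R_n<L_n\le\sqrt n$. For these parameters the number $p$ in the lemma equals $p_n$.

Let $E_n'$ and $E_n''$ be the images of the two sets of the lemma under the map $(x,t)\mapsto(\sqrt{\tau_n}\,x,\tau_nt)$. This map does not change the values of potentials at the origin. We call these sets the obstacles, and define
$$\Omega=\big(B_1(0)\times(-1,0)\big)\setminus\bigcup_j\bigcup_{n\in I_j}(E_n'\cup E_n'').$$
The obstacles accumulate only at $t=0$. So $\Omega$ is open, and $0\in\partial\Omega$.

For $n\in I_j$, the set $\Omega^c\cap\{-\tau_{n-1}\le t\le-\tau_{n+1}\}$ contains $E_n'\cup E_n''$. So its potential at the origin is at least $2^jp_n$. By (\ref{eqblocks}), these potentials have an infinite sum. The sequence $\tau_n$ satisfies (\ref{eqratio}), and $F$ is concave. By Corollary \ref{cor}, the origin is regular.

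Now consider the slabs formed with $t_k$. Order the obstacles by decreasing $|t|$. For each of $E_n'$ and $E_n''$, the value of $|t|$ on the preceding obstacle is larger by a factor of at least $\min\{L_n,n/L_n\}=L_n>R_n$. So each slab $\{-t_k\le t\le-t_{k+2}\}$ contains at most one obstacle. Denote it by $O_k$, with $O_k=\emptyset$ if there is none.

When $t_k<1$, we have $E_k\subset O_k\cup\{|x|\ge1\}$. Consider the function equal to $\big(h_{E_k}-|x|^2-4(t+2t_k)\big)^+$ for $t>-2t_k$ and to $0$ otherwise. It vanishes for $t<-t_k$ and in a neighborhood of $\{|x|\ge1\}$. So it belongs to $\cS_{O_k}^1$, and
$$h_{E_k}(0)\le h_{O_k}(0)+8t_k.$$
Each obstacle lies in at most three slabs. By Lemma \ref{lempair} and (\ref{eqblocks}),
$$\sum_kh_{O_k}(0)\le3C\sum_j2^{1-j}<\infty.$$
Since $\sum_kt_k<\infty$, the theorem follows. $\Box$

\begin{remark}
Theorem \ref{thmain} is a test in the form of Landis: its terms are potentials evaluated at the boundary point. We have not expressed them through a capacity, as Evans and Gariepy do for the heat equation. Two further questions are left open.
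\begin{description}
\item[\rm Q1] Can the exponent $m$ in (\ref{eqratio}) be chosen independently of $\Lambda/\lambda$? Theorem \ref{thsharp} shows only that no exponent below $1/2$ works for all operators.
\item[\rm Q2] Do geometric slabs suffice for the Pucci operators? Lemma \ref{lempair} relies on the non-convexity of $\xi\mapsto F(\xi\otimes\xi)$. For $\M^+$ and $\M^-$ this function is a multiple of $|\xi|^2$, so our example gives no information about them.
\end{description}
\end{remark}

\end{document}
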